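\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbb R}}
\newcommand\Sp{{\mathbb S}}
\newcommand\AAA{{\mathcal A}}
\newcommand\DD{{\mathcal D}}
\newcommand\JJ{{\mathcal J}}
\newcommand\KK{{\mathcal K}}
\newcommand\XX{{\mathcal X}}
\newcommand\GG{{\mathbf G}}
\newcommand\indiq{{\bf 1}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand\eps{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent{\it #1}}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defin}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Boltzmann equation with very soft potentials]{Uniqueness and regularity of weak solutions for the homogeneous Boltzmann equation with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study weak solutions of the spatially homogeneous Boltzmann equation without cutoff in $\R^3$, for very soft potentials $\gamma+2s\le0<\gamma+4s$. We obtain two results.

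(1) An initial datum in the critical Lebesgue space $L^{3/(3+\gamma+2s)}$, with a polynomial weight, has only one weak solution for short times. No entropy inequality is required, and for $\gamma>-2$ uniqueness holds among all measure solutions with bounded energy. The proof rests on a renormalization argument, made possible by the commutation of Gaussian convolutions with the angular part of the collision operator.

(2) For the kernels covered by the Fisher information theorem of Imbert, Silvestre and Villani, which include the inverse power laws, every $H$-solution with enough initial moments is classical for positive times and satisfies the $H$-theorem as an identity. It is $C^\infty$ if all the moments are finite. For data as in (1) with enough moments, uniqueness is then global in time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Boltzmann equation, motivation and main result}

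The velocity distribution $f=f(t,v)\ge0$ of a spatially homogeneous dilute gas solves
\begin{equation}\label{eq:B}
\partial_tf=Q(f,f):=\int_{\R^3}\!\int_{\Sp^2}B\,(f'f'_*-ff_*)\,d\sigma\,dv_*\quad\text{in }(0,\infty)\times\R^3,\qquad f(0)=f_0 .
\end{equation}
Here $f_*$, $f'$, $f'_*$ are the values of $f$ at $v_*$ and at
$$
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\,\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\,\sigma .
$$
We write $z=v-v_*$ for the relative velocity, $h=v'-v$ for the jump and $\theta$ for the angle between $z$ and $\sigma$, so that $|h|=|z|\sin(\theta/2)$. Throughout the paper the collision kernel has the form
\begin{equation}\label{eq:kernel}
B=\alpha(z)\,b(\cos\theta),\qquad\alpha(z)=|z|^\gamma,\qquad b(\cos\theta)\approx\theta^{-2-2s}\,\indiq_{\theta\le\pi/2},
\end{equation}
where $\approx$ stands for two-sided bounds and
\begin{equation}\label{eq:range}
0<s<1,\qquad\gamma>-3,\qquad\gamma+2s\le0<\gamma+4s .
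\end{equation}
The restriction to $\theta\le\pi/2$ is the usual symmetrization. A repulsive force decaying like the power $-1-1/s$ of the distance gives $\gamma=1-4s$. Hence \eqref{eq:range} contains all the very soft inverse power laws, from the inverse cube force ($s=1/2$) to the Coulomb force ($s=1$, excluded).

Two effects compete in \eqref{eq:B}. Grazing collisions act as a fractional diffusion of order $2s$, while the singularity of $\alpha$ produces a reaction term $(\alpha*f)\,f$. They balance in $L^p$ for
\begin{equation}\label{eq:p}
p:=\frac3{3+\gamma+2s}\in[1,2).
\end{equation}
When $\gamma+2s=0$ the mass is critical, as it is for the Keller--Segel equation in the plane. When $\gamma+2s<0$ the mass and the entropy are both supercritical.

\smallskip
Let us recall what is known. For $\gamma+2s>0$, weak solutions with finite moments and finite entropy dissipation are smooth, see Desvillettes, Wennberg \cite{DW} and Alexandre et al.\ \cite{AMUXY}. Uniqueness results in that range are due to Desvillettes, Mouhot \cite{DM}, Fournier, Mouhot \cite{FM} and Xu \cite{Xu}.

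For very soft potentials, Villani \cite{V98} constructed in 1998 global solutions, called $H$-solutions, for all data with finite energy and entropy. Golse, Imbert and Silvestre \cite{GIS} bounded the Hausdorff dimension of the singular times for suitably constructed ones. Fournier, Gu\'erin \cite{FG} and Alonso, Gervais, Lods \cite{AGL} proved uniqueness, stability or regularity under integrability conditions which are not provided by the entropy dissipation.

Following the work of Guillen and Silvestre \cite{GS} on the Landau equation, Imbert, Silvestre and Villani \cite{ISV} proved that the Fisher information decreases along \eqref{eq:B}, see also \cite{V25}. They deduced that a bounded and rapidly decaying datum has a global smooth solution. Dong, Guo and Ji \cite{DGJ} then obtained well-posedness for $\gamma+4s=1$ in negative Sobolev spaces which are critical up to a logarithm. These theorems produce one good solution. They do not exclude that the same datum has other $H$-solutions, and they do not apply to a datum which only has finite entropy. The regularity and the uniqueness of $H$-solutions are mentioned as unsettled in \cite[Section 1]{ISV}. For the Landau equation, a weak-strong uniqueness principle for smooth data with Maxwellian upper and lower bounds is due to Tabary \cite{Tabary}.

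\smallskip
We show that, for very soft inverse power laws and data with enough moments, \emph{every $H$-solution is classical for $t>0$, and it is the only weak solution as soon as the datum lies in a weighted $L^p$ space with the critical exponent \eqref{eq:p}.}

\subsection{Mathematical analysis of the equation}

Solutions formally conserve mass, momentum and energy, and we normalize the mass to $1$. They also formally satisfy the $H$-theorem
\begin{equation}\label{eq:H}
H(f(t))+\int_0^tD(f(\tau))\,d\tau=H(f_0),
\end{equation}
where
$$
H(f)=\int f\log f,\qquad D(f)=\frac14\iiint B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}.
$$
We set $\jap v=(1+|v|^2)^{1/2}$, $p_s=3/(3-2s)$ and
$$
M_\ell(f)=\int\jap v^\ell f(dv),\qquad J(f)=\sup_{v}\int|v-v_*|^\gamma f(dv_*).
$$
The condition $\gamma+4s>0$ means that $p<p_s$. For a function $\varphi$ on $\R^3$ we define
$$
L\varphi(v,v_*)=\lim_{\eps\to0}\int_{\theta>\eps}b\,(\varphi'-\varphi)\,d\sigma,\qquad\AAA\varphi(v,v_*)=\tfrac12\bigl(L\varphi(v,v_*)+L\varphi(v_*,v)\bigr).
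$$
The integral of $b\,h$ over $\{\theta>\eps\}$ is a bounded multiple of $z$, and $\int b\,|h|^2d\sigma\lesssim|z|^2$. Taylor's formula therefore gives
\begin{equation}\label{eq:Taylor}
|L\varphi|\lesssim|z|\,|\nabla\varphi(v)|+|z|^2\sup_{\mathfrak B}|\nabla^2\varphi|,\qquad|\AAA\varphi|\lesssim|z|^2\sup_{\mathfrak B}|\nabla^2\varphi|,
\end{equation}
where $\mathfrak B$ is the closed ball with diameter $[v,v_*]$. The same bounds hold before taking the limit in $\eps$. We set $\alpha\AAA\varphi=0$ when $z=0$.

\begin{defin}\label{def:weak}
A weak solution on $[0,T]$ is a narrowly continuous curve of probability measures $f(t)$ such that $M_2(f(t))$ is bounded and
\begin{equation}\label{eq:weak}
\int\varphi\,f(t)=\int\varphi\,f_0+\int_0^t\!\iint\alpha\,\AAA\varphi\;ff_*\,d\tau\qquad\forall\,\varphi\in C^\infty_c(\R^3),\ t\in[0,T].
\end{equation}
If $\gamma\le-2$ we also require that $U_f:=\|\jap v^\gamma f\|_{L^{p_s}}\in L^1(0,T)$. If $\gamma>-2$ we set $U_f:=0$.
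\end{defin}

The extra requirement for $\gamma\le-2$ gives a meaning to \eqref{eq:weak}, see \eqref{eq:P1} below. Nothing is assumed on the entropy.

\begin{defin}\label{def:H}
Let $f_0$ be a probability density with finite energy and entropy. An $H$-solution is a narrowly continuous curve of probability densities on $[0,\infty)$ which conserves momentum and energy, satisfies \eqref{eq:H} with ``$\le$'' in place of ``$=$'', and satisfies \eqref{eq:weak} with the inner double integral replaced by
$$
-\frac14\iiint B\,(f'f'_*-ff_*)\,(\varphi'+\varphi'_*-\varphi-\varphi_*).
$$
\end{defin}

\begin{theo}[\cite{V98,ADVW}, {\cite[Section 2]{AMUXY}}]\label{theo:exist}
Any probability density $f_0$ with finite energy and entropy has at least one $H$-solution. Any $H$-solution satisfies
\begin{equation}\label{eq:dissip}
\int_0^T\|\jap v^\gamma f(t)\|_{L^{p_s}}\,dt\le C,
\end{equation}
where $C$ only depends on $B$, $T$ and upper bounds for $M_2(f_0)$ and $H(f_0)$.
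\end{theo}

A sharper weight is given in \cite{CS}. By \eqref{eq:dissip}, every $H$-solution is a weak solution. Indeed, the two collision integrals agree when they are restricted to $\theta>\eps$, and both converge as $\eps\to0$.

\smallskip
We introduce the weight exponent and the critical class
$$
k:=\max\Bigl(2,\frac{3|\gamma|}{2s}-2\Bigr)\in[2,4),\qquad\XX:=\Bigl\{f\ge0;\ \int f=1,\ \int(f+f^p)\,\jap v^k<\infty\Bigr\}.
$$
For inverse power laws we have $k<5/2$, and $k=2$ when $\gamma\ge-2$. Our first result is the following.

\begin{theo}\label{theo:uniq}
Assume \eqref{eq:kernel}--\eqref{eq:range}. Any $f_0\in\XX$ has at least one global weak solution. Let $f$ and $\tilde f$ be two weak solutions on $[0,T]$ with datum $f_0$.

(i) They coincide on $[0,T_0]$ for some $T_0>0$, and
\begin{equation}\label{eq:Kato}
t\,J(f(t))\to0\quad\text{as }t\to0 .
\end{equation}

(ii) If $\tilde f(t)\in\XX$ for all $t\in[0,T)$, they coincide on $[0,T]$.

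(iii) If $\gamma+2s=0$, then $\XX$ consists of all the probability densities with finite energy, and $f=\tilde f$ on $[0,T]$ without any further condition.
\end{theo}

In \cite{FG}, both solutions are assumed to satisfy $J(f)\in L^1(0,T)$. In \cite{DGJ}, the stability estimate uses Sobolev bounds on both solutions, and the logarithmic correction leaves out the space $L^p$ itself, although some data outside $L^p$ are allowed. Theorem~\ref{theo:uniq} only imposes a condition on the datum. To our knowledge it is new even for $f_0\in C_c^\infty(\R^3)$.

\medskip
For the global theory we assume the hypothesis of \cite[Theorem 1.2]{ISV}, namely
\begin{equation}\label{eq:F}
|\gamma|\le2\sqrt{\Lambda_b},
\end{equation}
where $\Lambda_b$ is the best constant in the logarithmic Sobolev type inequality on the sphere introduced there. It is proved in \cite{ISV} that $\Lambda_b\ge1$, so that \eqref{eq:F} holds for every $b$ when $\gamma\ge-2$. For the remaining inverse power laws, \eqref{eq:F} is checked in \cite{ISV} by a numerical comparison of kernels. We use \eqref{eq:F} only through the next statement, which combines the monotonicity of the Fisher information with the local theory of Henderson, Snelson and Tarfulea.

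\begin{theo}[{\cite[Theorems 1.6 and 2.1]{ISV}}, \cite{HST1,HST2}]\label{theo:ISV}
Assume \eqref{eq:kernel}, \eqref{eq:range} and \eqref{eq:F}. For any integer $n$ there is $q=q(n)\ge n$ with the following property. If $g_0$ is a probability density and $\jap v^qg_0\in L^\infty$, there is a global solution $g$ with datum $g_0$ such that $\jap v^ng\in L^\infty((0,T)\times\R^3)$ for all $T$. It is classical for $t>0$, and
\begin{equation}\label{eq:smooth}
\jap v^n\,\nabla_v^j\,g\in L^\infty((\tau,T)\times\R^3)\qquad\forall\,j\le n,\ 0<\tau<T<\infty .
\end{equation}
If $\jap v^qg_0\in L^\infty$ for every $q$, then $g$ is $C^\infty$ for $t>0$.
\end{theo}

Our second result extends this regularity to all $H$-solutions.

\begin{theo}\label{theo:reg}
Assume \eqref{eq:kernel}, \eqref{eq:range} and \eqref{eq:F}. For any integer $n$ there is $\ell=\ell(n,B)$ such that the following holds. Let $f_0$ be a probability density with $H(f_0)<\infty$ and $M_\ell(f_0)<\infty$. Then every $H$-solution $f$ with datum $f_0$ is classical on $(0,\infty)\times\R^3$, and satisfies \eqref{eq:smooth} and the identity \eqref{eq:H}. If all the moments of $f_0$ are finite, then $f\in C^\infty((0,\infty)\times\R^3)$ and $f(t)$ is a Schwartz function for $t>0$.

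If moreover $f_0\in\XX$, then $f$ is the only weak solution on $[0,\infty)$.
\end{theo}

The number of moments is expected to grow with $n$, since for soft potentials slowly decaying data may gain only finitely many derivatives \cite{HJ}. We leave two questions open: the regularity of $H$-solutions which only have finite energy, and the uniqueness for data outside $\XX$ when $\gamma+2s<0$. For data with finite entropy and enough moments, Theorems \ref{theo:uniq} and \ref{theo:reg} show that $H$-solutions can only branch at $t=0$.

\medskip
Our strategy is the one used by Carrapatoso and Mischler \cite{CM} for the parabolic-parabolic Keller--Segel equation, after Fournier, Hauray, Mischler \cite{FHM} and Ega\~na, Mischler \cite{EM}. One first renormalizes an arbitrary weak solution in the manner of DiPerna and Lions \cite{DL}. One then absorbs the critical nonlinearity by using that the part of the solution above a high level is small. This gives \emph{a posteriori} a scale invariant bound which vanishes at $t=0$, here \eqref{eq:Kato}, and uniqueness follows as in Ben-Artzi's work \cite{BA}. The dissipation supplies times from which the argument can be restarted.

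Each stage needs a new argument here. In \cite{CM} the dissipation makes the reaction term integrable, which is what the commutator lemma of \cite{DL} requires. This is not available for $(\alpha*f)f$ when $\gamma+2s<0$, and the commutator estimates used in \cite{AMUXY} for solutions which are only in $L^1$ assume $\gamma+2s>0$. We mollify with a Gaussian, which commutes with the angular part of the operator by Bobylev's identity \cite{Bob}. The only commutator left involves $\alpha$, and we absorb it in the dissipation. Next, we do not know that any critical norm of the solution is finite. We replace the $L^p$ estimates by an induction on dyadic levels, in which each level only involves the lower ones. The damping of high levels by long jumps which drives this induction is due to Silvestre \cite{Sil}, and it appears in integral form in \cite{GIS}. Finally, we replace the contraction argument on the mild formulation by a Nagumo type argument based on the stability estimate of \cite{FG}.

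\medskip
Section~\ref{sec:est} contains the renormalization and the level set estimate. Theorem~\ref{theo:uniq} is proved in Section~\ref{sec:uniq} and Theorem~\ref{theo:reg} in Section~\ref{sec:reg}. Three classical identities are recalled in the Appendix.

\section{A priori and a posteriori estimates}\label{sec:est}

\subsection{Elementary bounds}

For a probability measure $f$ and $\varrho\le1$, let
$$
P^\varrho_f(v):=\int_{|z|\le\varrho}|z|^{\gamma+2}f(dv_*).
$$
Since \eqref{eq:range} implies $\gamma+2s>-3/2$, H\"older's inequality gives
\begin{equation}\label{eq:P}
P_f^\varrho(v)\lesssim\begin{cases}\varrho^{\gamma+2}\,f(B(v,\varrho))&\text{if }\gamma>-2,\\ \varrho^{\gamma+2+2s}\,\|f\|_{L^{p_s}(B(v,\varrho))}&\text{if }\gamma\le-2 .\end{cases}
\end{equation}
If $\gamma\le-2$, we deduce that $P^1_f(v)\lesssim\varrho^{\gamma+2}+\varrho^{\gamma+2+2s}\jap v^{|\gamma|}U_f$. Optimizing in $\varrho$, we find
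$$
P^1_f(v)\lesssim\bigl(\jap v^{|\gamma|}(1+U_f)\bigr)^\vartheta,\qquad\vartheta=\frac{|\gamma|-2}{2s}.
$$
Because $|\gamma|<\min(3,4s)$, we have $\vartheta<2/3$ and $|\gamma|\vartheta<2$. In all cases there is thus $\kappa\in(0,\min(2,|\gamma|)]$ such that
\begin{equation}\label{eq:P1}
P^1_f(v)\lesssim A_f\,\jap v^{2-\kappa},\qquad A_f:=(1+U_f)^{2/3}.
\end{equation}
Together with \eqref{eq:Taylor}, this shows that if $\ell\ge2$ and $|\nabla^2\varphi|\le\jap v^{\ell-2}$, then
\begin{equation}\label{eq:mom}
\iint\alpha\,|\AAA\varphi|\,ff_*\lesssim A_f\,M_{\ell-\kappa}(f).
\end{equation}
We denote by $W_2$ the quadratic Wasserstein distance.

\begin{lem}\label{lem:elem}
Let $f$ be a weak solution on $[0,T]$. The constants below depend on $B$, $T$ and upper bounds for $\sup_tM_2(f)$ and $\|U_f\|_{L^1(0,T)}$.

(a) If $\ell\ge2$ and $M_\ell(f_0)\le M$, then $M_\ell(f(t))\le C(\ell,M)$, and \eqref{eq:weak} holds for every $\varphi\in C^2$ with $|\nabla^2\varphi|\lesssim\jap v^{\ell-2}$.

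(b) For $0\le\tau\le t\le T$, there holds
$$
W_2(f(t),f(\tau))^2\le C\int_\tau^tA_f\le C\,(t-\tau)^{1/3}.
$$

(c) A sequence of weak solutions for which $\sup_tM_2(f)$ and $\|U_f\|_{L^1}$ are bounded has a subsequence which converges narrowly, for every $t$, to a weak solution.
\end{lem}

\begin{proof}
For (a), we test \eqref{eq:weak} with $\jap v^\ell\chi(v/R)$, where $\chi$ is a smooth cutoff, and let $R\to\infty$. By \eqref{eq:mom},
$$
M_\ell(f(t))\le M_\ell(f_0)+C\sup_{[0,T]}M_{\ell-\kappa}(f)\int_0^TA_f .
$$
We conclude by induction, in steps of length $\kappa$. The extension of \eqref{eq:weak} follows by dominated convergence.

For (b), we use a simple form of the comparison between the Wasserstein and Zolotarev distances \cite{Rio,BB}. Let $\varphi$ be bounded and Lipschitz, and set
$$
\varphi_1(v)=\inf_w\bigl[\varphi(w)+|v-w|^2\bigr],\qquad\varphi_2(v)=\sup_w\bigl[\varphi_1(w)-2|v-w|^2\bigr].
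$$
Then $\varphi_1\le\varphi_2\le\varphi$, and $\nabla\varphi_2$ is $4$-Lipschitz by \cite{LL}. Applying \eqref{eq:weak} and \eqref{eq:mom} to mollifications of $\varphi_2$, we get
$$
\int\varphi_1f(t)-\int\varphi f(\tau)\le\int\varphi_2\,(f(t)-f(\tau))\le C\int_\tau^tA_f .
$$
By Kantorovich duality, the supremum of the left-hand side over $\varphi$ is $W_2^2$. The last bound in (b) is H\"older's inequality.

For (c), the convergence of a subsequence follows from (b) and the energy bound, and the bound on $U_f$ passes to the limit by Fatou's lemma. Let $\varphi\in C_c^\infty$. On $\{|z|\ge\varrho\}$ the function $\alpha\AAA\varphi$ is continuous and grows less than quadratically. By \eqref{eq:P}, the region $\{|z|\le\varrho\}$ contributes at most $o(1)(1+U_f)$ to the collision integral as $\varrho\to0$, uniformly in $f$. We may thus pass to the limit in \eqref{eq:weak}.
\end{proof}

\subsection{Renormalization}

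We fix a smooth convex function $\beta$ on $\R$ with $\beta=0$ on $(-\infty,1]$ and $\dot\beta=1$ on $[2,\infty)$. Dots denote derivatives, primes being kept for collisions. For $K>0$ and $x,y\ge0$ we set
\begin{gather*}
\beta_K(x)=K\beta(x/K),\qquad\zeta_K(x)=x-\beta_K(x),\qquad\Phi_K(x)=x\dot\beta_K(x)-\beta_K(x),\\
d_K(x,y)=\beta_K(x)-\beta_K(y)-\dot\beta_K(y)\,(x-y)\ge0 .
\end{gather*}
The function $\beta_K$ is nonincreasing in $K$, the function $\zeta_K$ is concave, and
\begin{equation}\label{eq:beta}
\min(x,K)\le\zeta_K(x)\le\min(x,2K),\qquad0\le\Phi_K(x)\le2K\,\indiq_{x>K}\lesssim\beta_{K/2}(x).
\end{equation}
We shall also use that
\begin{equation}\label{eq:d}
x\,|\dot\beta_K(x)-\dot\beta_K(y)|\lesssim d_K(x,y)+\sqrt{\zeta_K(x)\,d_K(x,y)} .
\end{equation}
Indeed, if $x\ge4K$, then $d_K(x,y)=\int_y^x(x-\xi)\ddot\beta_K(\xi)\,d\xi\ge\frac x2\,(1-\dot\beta_K(y))$. If $x\le4K$, we use that $\dot\beta_K$ is $C/K$-Lipschitz, so that $|\dot\beta_K(x)-\dot\beta_K(y)|^2\lesssim d_K(x,y)/K$.

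Let $G_\delta$ be the centered Gaussian density on $\R^3$ with covariance $\delta^2\,\mathrm{Id}$. For small $\delta$ and a weak solution $f$, we define
$$
g:=G_\delta*f,\qquad\lambda:=|\log\delta|,\qquad r:=\delta\lambda^3,\qquad\omega_r(z):=\omega(|z|/r),\qquad\alpha_r:=\alpha\,\omega_r .
$$
Here $\omega$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Note that $M_\ell(g)\lesssim M_\ell(f)$ and $U_g\lesssim U_f$.

\begin{prop}\label{prop:renorm}
Let $f$ be a weak solution on $[0,T]$, let $K>0$ and $0\le\psi\in C_c^\infty(\R^3)$, and set
$$
\DD_\delta:=\iiint\alpha_r\,b\;g_*\,\psi'\,d_K(g,g').
$$
Then, for a.e.\ $t$,
\begin{equation}\label{eq:renorm}
\frac d{dt}\int\psi\,\beta_K(g)+\frac12\DD_\delta\le C_0\int\psi\,\Phi_K(g)\,(\alpha*g)+\iint\alpha_r\,\beta_K(g)\,g_*\,L\psi+e_\delta(t),
\end{equation}
where $C_0$ only depends on $B$, and $e_\delta\to0$ in $L^1(0,T)$ as $\delta\to0$.
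\end{prop}

\begin{proof}
We drop the index $K$. In this proof the implicit constants may depend on $K$, $\psi$ and the energy bound, but not on $\delta$ or $t$. We write $V=(v,v_*)$ for the arguments of $f\otimes f$ and $X=(x,x_*)$ for those of $g\otimes g$. The letters $z$ and $h$ refer to the pair being integrated. We set $\GG=G_\delta\otimes G_\delta$ and $\hat g=G_{2\delta}*f$.

For any fixed $j$ and $n$, we have
\begin{align}
(1+|y|/\delta)^j\,G_\delta(y)&\lesssim\lambda^j\,G_\delta(y)\,\indiq_{|y|\le\delta\lambda}+\delta^nG_{2\delta}(y),\label{eq:G1}\\
\sup_{|w|\le\delta/\lambda}G_\delta(y+w)&\lesssim G_\delta(y)\,\indiq_{|y|\le\delta\lambda}+\delta^nG_{2\delta}(y),\label{eq:G2}
\end{align}
and \eqref{eq:G1} also holds in $\R^6$. We take $n=10$. By \eqref{eq:G1}, $|\nabla^jg|\lesssim(\lambda/\delta)^j(g+1)$ for $j\le2$. Hence $u:=\psi\,\dot\zeta(g)\ge0$ satisfies
\begin{equation}\label{eq:u}
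|\nabla^ju|\lesssim(\lambda/\delta)^j\,\indiq_E\quad(j\le2),\qquad E:=\{x\in\Supp\psi;\ g(x)\le2K\}.
\end{equation}
By Lemma~\ref{lem:elem}(a), $G_\delta(x-\cdot)$ is an admissible test function, and $g(t,x)$ is absolutely continuous in $t$. We write $\alpha=\alpha_0+\alpha_1$ with $\alpha_1=\max(|z|,\delta/\lambda)^\gamma$. The chain rule gives
$$
\frac d{dt}\int\psi\,\zeta(g)=I_0+I_1,\qquad I_i:=\iint\alpha_i\,\AAA(G_\delta*u)\,ff_* .
$$
We bound this quantity from below in four steps, and conclude in a fifth.

\step{Step 1. Very small relative velocities.} On the support of $\alpha_0$ we have $|z|\le\delta/\lambda$. Using \eqref{eq:Taylor}, \eqref{eq:G2} and \eqref{eq:u}, and integrating first in $v_*$, we get
$$
|I_0|\lesssim\frac{\lambda^2}{\delta^2}\Bigl(\int_Eg(x)\sup_{|v-x|\le\delta\lambda}P^\delta_f(v)\,dx+\delta^n\int P_f^1(v)\,f(dv)\Bigr).
$$
On $E$ we have $g\le2K$. We bound the supremum by \eqref{eq:P}, with the ball $B(x,2\delta\lambda)$. For $\varrho\le1$ we have $\int f(B(x,\varrho))\,dx\lesssim\varrho^3$ and, when $\gamma\le-2$,
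$$
\int_{\Supp\psi}\|f\|_{L^{p_s}(B(x,\varrho))}\,dx\lesssim\varrho^{3-2s}\,U_f .
$$
Using \eqref{eq:P1} for the last term, we obtain $|I_0|\lesssim\lambda^5\delta^{3+\gamma}(1+U_f)$.

\step{Step 2. Moderately small relative velocities.} By symmetry we may replace $\AAA$ by $L$ in $I_1$. The commutation identity \eqref{eq:Bob} then gives
$$
I_1=\iint W\,Lu\,dx\,dx_*,\qquad W:=\GG*(\alpha_1\,f\otimes f),\qquad0\le W\le(\delta/\lambda)^\gamma g\,g_* .
$$
If $g(x)>2K$, then $u(x)=0$, and so $Lu(x,x_*)\ge0$. If $g(x)\le2K$ and $|z|\le2r$, then $W\lesssim(\delta/\lambda)^\gamma g_*$, and $|Lu|\lesssim\lambda^8$ by \eqref{eq:Taylor} and \eqref{eq:u}. Therefore
$$
\iint(1-\omega_r)\,W\,Lu\ge-C\,\lambda^8(\delta/\lambda)^\gamma r^3\ge-C\,\lambda^{20}\delta^{3+\gamma}.
$$

\step{Step 3. The main term.} On the support of $\omega_r$ we write $W=\alpha\,gg_*+Z$. The definitions of $\zeta$, $\Phi$ and $d$ give the pointwise identity
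\begin{equation}\label{eq:alg}
g\,(u'-u)=\zeta(g)\,(\psi'-\psi)-\bigl(\psi'\Phi(g')-\psi\,\Phi(g)\bigr)+\psi'\,d(g,g').
\end{equation}
We integrate it against $\alpha_rb\,g_*$ over $\{\theta>\eps\}$, apply the cancellation lemma \eqref{eq:cancel} to the middle term, and let $\eps\to0$. This shows that $\DD_\delta<\infty$ and
$$
\iint\alpha_r\,gg_*\,Lu\ge\iint\alpha_r\,\zeta(g)\,g_*\,L\psi-C_0\int\psi\,\Phi(g)\,(\alpha*g)+\DD_\delta .
$$

\step{Step 4. The commutator.} It remains to estimate $I_Z:=\iint\omega_r\,Z\,Lu$, where
$$
Z(X)=\int\GG(X-V)\,\bigl(\alpha_1(V)-\alpha(X)\bigr)\,(f\otimes f)(dV).
$$
Let $X'=(x',x'_*)$. The exchange of $X$ and $X'$ preserves $\alpha$, $\omega_r$, $|h|$ and the measure $b\,d\sigma\,dX$. Hence
$$
I_Z=-\frac12\iiint\omega_r\,b\,\bigl(Z(X')-Z(X)\bigr)\,(u'-u).
$$
Set $\GG^\sharp(Y)=(1+|Y|/\delta)\,\GG(Y)$. Since $|X'-X|=\sqrt2\,|h|$ and $|e^a-e^c|\le|a-c|\max(e^a,e^c)$, we have
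$$
|\GG(X'-V)-\GG(X-V)|\lesssim\min(1,|h|/\delta)\,\bigl(\GG^\sharp(X-V)+\GG^\sharp(X'-V)\bigr).
$$
Using the exchange once more, we find
$$
|I_Z|\lesssim\iiint\omega_r\,b\,\min(1,|h|/\delta)\,|u'-u|\;Z^\sharp(X),
$$
where $Z^\sharp$ is defined like $Z$, with $\GG^\sharp$ and $|\alpha_1(V)-\alpha(X)|$ in the integral. If $|z|=|x-x_*|\ge r$ and $|X-V|\le\delta\lambda$, then $|\alpha_1(V)-\alpha(X)|\lesssim\delta\lambda\,|z|^{\gamma-1}$. For the other values of $V$ we use \eqref{eq:G1} and the bound $|\alpha_1(V)-\alpha(X)|\le\delta^{-4}$. Thus
$$
Z^\sharp\lesssim\lambda^2\frac\delta{|z|}\,\alpha\,gg_*+\delta^{n-4}\,\hat g\,\hat g_*\qquad\text{for }|z|\ge r .
$$
Since $\min(1,|h|/\delta)\,|u'-u|\lesssim\lambda|h|^2/\delta^2$, the last term contributes $O(\delta)$ to $|I_Z|$. Therefore
$$
|I_Z|\lesssim\iiint\alpha_r\,b\;\varpi\,g_*\,g\,|u'-u|+\delta,\qquad\varpi:=\lambda^2\frac\delta{|z|}\min(1,|h|/\delta),
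$$
and $\varpi\le1/\lambda$ on the support of $\alpha_r$. From \eqref{eq:d} and $g\,\dot\zeta(g)\le\zeta(g)$, we have
$$
g\,|u'-u|\lesssim\psi'\,d(g,g')+\psi'\sqrt{\zeta(g)\,d(g,g')}+\zeta(g)\,|h| .
$$
For $\delta$ small, Young's inequality gives
$$
|I_Z|\le\frac12\DD_\delta+C\iiint\alpha_r\,b\;\zeta(g)\,g_*\,\bigl(\varpi^2+\varpi|h|\bigr)+C\delta .
$$
Let $a=\min(1-s,(3+\gamma)/2)$. For $|z|\ge\delta$, using $\min(1,|h|/\delta)\le(|h|/\delta)^{1-a}$ in the second integral, we have
$$
\int b\,\varpi^2\,d\sigma\lesssim\lambda^4\Bigl(\frac\delta{|z|}\Bigr)^{2-2s}\le\lambda^4\delta^a|z|^{-a},\qquad\int b\,\varpi|h|\,d\sigma\lesssim\lambda^2\delta^a|z|^{1-a}.
$$
The integral $\iint\zeta(g)\,g_*\,(|z|^{\gamma-a}+|z|^{\gamma+1-a})$ is bounded. This follows from $\zeta(g)\le2K$ and $\gamma-a>-3$ where $|z|\le1$, and from $\zeta(g)\le g$ and the energy bound elsewhere. We obtain $|I_Z|\le\frac12\DD_\delta+C\lambda^4\delta^a$.

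\step{Step 5. Conclusion.} The previous steps show that
\begin{equation}\label{eq:super}
\frac d{dt}\int\psi\,\zeta(g)\ge\iint\alpha_r\,\zeta(g)\,g_*\,L\psi-C_0\int\psi\,\Phi(g)\,(\alpha*g)+\frac12\DD_\delta-o(1)(1+U_f).
\end{equation}
On the other hand, $\frac d{dt}\int\psi g=\iint\alpha\,\AAA(G_\delta*\psi)\,ff_*$. By \eqref{eq:mom}, this converges in $L^1(0,T)$ to $\iint\alpha\,\AAA\psi\,ff_*$. The quantity
$$
\iint\alpha_r\,gg_*\,L\psi=\iint\alpha_r\,gg_*\,\AAA\psi
$$
has the same limit for a.e.\ $t$, by the argument of Lemma~\ref{lem:elem}(c), and it is dominated by $CA_f$. Thus $\frac d{dt}\int\psi g=\iint\alpha_r\,gg_*\,L\psi+o(1)$ in $L^1(0,T)$. Subtracting \eqref{eq:super} gives \eqref{eq:renorm}.
\end{proof}

\subsection{The mass above a given level}

We first estimate the rate at which a particle jumps out of a small set. The weight $\jap v^k$ is chosen to make this rate uniform in $v$.

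\begin{lem}\label{lem:escape}
Let $K_*,R_*\ge1$. There are $a_0,c_0>0$, depending only on $B$, $K_*$ and $R_*$, with the following property. Assume that $g\ge0$, that $\int_{B(0,R_*)}\min(g,2K_*)\ge1/2$, that $r\le a_0$, and that the set $E$ satisfies $\int_E\jap v^k\le a$ with $0<a\le a_0$. Then
$$
\iint\alpha_r\,b\;g_*\,\indiq_{|h|\le1,\ v'\notin E}\,d\sigma\,dv_*\ge c_0\,a^{-2s/3}\qquad\forall\,v\in\R^3 .
$$
\end{lem}

\begin{proof}
Choose $r_0\le1$ such that $2K_*|B(0,r_0)|\le1/4$. Fix $v$, and let $\tilde g$ be the restriction of $\min(g,2K_*)$ to $B(0,R_*)\setminus B(v,r_0)$. Its mass is at least $1/4$. On its support $|z|\approx\jap v$, and $\alpha_r=\alpha$ if $a_0\le r_0/2$.

Let $\pi$ be the image of the measure $B\,\tilde g_*\,d\sigma\,dv_*$ under $(\sigma,v_*)\mapsto h$. For $\varrho\le r_0/4$ and $\mathcal C=\{\varrho\le|h|\le2\varrho\}$, integration in $\theta$ gives
$$
\pi(\mathcal C)\gtrsim\jap v^{\gamma+2s}\varrho^{-2s}.
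$$
By Carleman's formula \eqref{eq:Carl}, $\pi$ has the density
$$
\frac4{|h|}\int_{y\perp h}\tilde g(v+h+y)\,|z|^{\gamma-1}\,b\;dy\lesssim\jap v^{\gamma+1+2s}\,|h|^{-3-2s}.
$$
Since $|E\cap B(v,1)|\lesssim a\jap v^{-k}$, we get
$$
\pi\bigl(\mathcal C\cap(E-v)\bigr)\lesssim a\,\jap v^{1-k}\varrho^{-3}\,\pi(\mathcal C).
$$
We choose $\varrho^3=C\,a\,\jap v^{1-k}$, with $C$ so large that the left-hand side is at most $\pi(\mathcal C)/2$. This choice satisfies $\varrho\le r_0/4$ if $a_0$ is small. The integral in the statement is then at least
$$
\tfrac12\,\pi(\mathcal C)\gtrsim a^{-2s/3}\jap v^{\gamma+2s(k+2)/3},
$$
and the last exponent is nonnegative by the definition of $k$.
\end{proof}

Let $f$ be a weak solution with $\sup_tM_k(f)\le M$. We denote by $f^{ac}$ and $f^{sing}$ the absolutely continuous and singular parts of $f(t)$, and we define
$$
m(t,K):=\int\jap v^k\beta_K(f^{ac})\,dv+\int\jap v^kf^{sing}(dv),\qquad\JJ(t,K):=\int_0^K\Bigl(\frac{m(t,\xi/2)}\xi\Bigr)^{1+\gamma/3}d\xi .
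$$
The function $m$ is nonincreasing in $K$ and bounded by $M$. Thus $\JJ(t,K)\lesssim K^{|\gamma|/3}$.

\begin{lem}\label{lem:level}
There is $C=C(B,M)$ such that, for $K\ge1$ and $t\in[0,T]$, the inequality
\begin{equation}\label{eq:level}
m(t,K)\le e^{-\mu t}m(0,K)+C\int_0^te^{-\mu(t-\tau)}\bigl(A_f(\tau)+\JJ(\tau,K)\bigr)\,m(\tau,K/2)\,d\tau
\end{equation}
holds with $\mu=0$. Moreover, for any $K_*\ge1$ there are $a_1,c_1>0$, depending only on $B$, $M$ and $K_*$, such that \eqref{eq:level} holds with $\mu=c_1a^{-2s/3}$ whenever $0<a\le a_1$ and
\begin{equation}\label{eq:hyp}
m(\tau,K_*)\le1/8,\qquad m(\tau,K/2)\le aK\qquad\forall\,\tau\in[0,t].
\end{equation}
\end{lem}

\begin{proof}
Let $m^\delta$ and $\JJ^\delta$ be the same quantities for $g=G_\delta*f$. We omit the time variable. As $\delta\to0$, we have $g\to f^{ac}$ a.e.\ and $\jap v^kg\to\jap v^kf$ narrowly. Writing $\beta_K(g)=g-\zeta_K(g)$, we deduce that $m^\delta\to m$ and $\JJ^\delta\to\JJ$ at every time.

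We apply Proposition~\ref{prop:renorm} with $\psi=\jap v^k\chi(v/R)$. Here $R\ge1$ and $\chi$ is a smooth cutoff, with values in $[0,1]$, equal to $1$ on $B(0,2)$. Then $|\nabla^j\psi|\lesssim\jap v^{k-j}$ for $j\le2$, uniformly in $R$.

\step{Step 1. The source terms.} We claim that the two integrals on the right-hand side of \eqref{eq:renorm} are bounded by
\begin{equation}\label{eq:source}
C\,\bigl(A_f+\JJ^\delta(K)\bigr)\,m^\delta(K/2).
\end{equation}
By \eqref{eq:beta},
\begin{equation}\label{eq:cheb}
|\{g>\xi\}|\le\int_{g>\xi}\jap v^k\lesssim m^\delta(\xi/2)/\xi .
\end{equation}
Moreover $J(\indiq_E)\lesssim|E|^{1+\gamma/3}$ for any set $E$. The layer cake formula therefore gives
$$
J(\zeta_K(g))+K\,|\{g>K\}|^{1+\gamma/3}\lesssim\int_0^K|\{g>\xi\}|^{1+\gamma/3}d\xi\lesssim\JJ^\delta(K).
$$
In both integrals we split $g_*=\zeta_K(g_*)+\beta_K(g_*)$. For the first one, \eqref{eq:beta} gives
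$$
\int\psi\,\Phi_K(g)\,(\alpha*\zeta_K(g))\lesssim m^\delta(K/2)\,\JJ^\delta(K).
$$
Separating the regions $|z|\le1$, where $\jap v\approx\jap{v_*}$, and $|z|>1$, we also have
\begin{align*}
\int\psi\,\Phi_K(g)\,(\alpha*\beta_K(g))&\lesssim K\int\beta_K(g_*)\int_{g>K}\jap v^k|z|^\gamma\,dv\,dv_*\\
&\lesssim\bigl(K\,|\{g>K\}|^{1+\gamma/3}+m^\delta(K/2)\bigr)\,m^\delta(K).
\end{align*}
We turn to the second integral. By \eqref{eq:Taylor},
\begin{align*}
\alpha\,|L\psi|&\lesssim\jap v^k|z|^\gamma+\jap v^k\jap{v_*}^k,\\
\alpha\,|\AAA\psi|&\lesssim\jap v^{k-2}|z|^{\gamma+2}\indiq_{|z|\le1}+\jap v^k\jap{v_*}^k .
\end{align*}
The first bound yields
$$
\iint\alpha_r\,\beta_K(g)\,\zeta_K(g_*)\,L\psi\lesssim\bigl(1+\JJ^\delta(K)\bigr)\,m^\delta(K).
$$
In the remaining part we may replace $L$ by $\AAA$, by symmetry. The second bound and \eqref{eq:P1}, applied to $g$, yield
$$
\iint\alpha_r\,\beta_K(g)\,\beta_K(g_*)\,\AAA\psi\lesssim A_f\,m^\delta(K).
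$$
Since $m^\delta(K)\le m^\delta(K/2)\lesssim M$ and $A_f\ge1$, the claim follows.

\step{Step 2. The damping.} Assume \eqref{eq:hyp} and fix $\tau\le t$. Choose $R_*=R_*(M)$ such that $g$ has mass at most $1/4$ outside $B(0,R_*)$. For $\delta$ small enough, depending on $\tau$, we have
$$
\int_{B(0,R_*)}\min(g,2K_*)\ge\frac34-m^\delta(K_*)\ge\frac12,\qquad\int_{g>K}\jap v^k\le C\,a .
$$
We apply Lemma~\ref{lem:escape} with $E=\{g>K\}$. If $v'\notin E$, then $d_K(g,g')=\beta_K(g)$. If $|v|\le R$ and $|h|\le1$, then $\psi'\approx\jap v^k$. For suitable $a_1$ and $c_1$ we thus have
\begin{equation}\label{eq:damp}
\frac12\DD_\delta\ge\mu\int_{|v|\le R}\jap v^k\beta_K(g),\qquad\mu=c_1a^{-2s/3}.
\end{equation}
When $\mu=0$, this inequality needs no assumption.

\step{Step 3. Passing to the limit.} Let $m_R^\delta=\int\psi\,\beta_K(g)$. By \eqref{eq:renorm},
$$
\frac d{d\tau}\bigl(e^{\mu\tau}m_R^\delta\bigr)\le e^{\mu\tau}\bigl(\Theta^\delta_R+e_\delta\bigr),
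$$
where $\Theta_R^\delta$ is the sum of \eqref{eq:source} and of $\mu\,m_R^\delta-\DD_\delta/2$. We have $\Theta_R^\delta\le C(K,\mu)\,A_f$. By \eqref{eq:damp}, for a.e.\ $\tau$,
$$
\limsup_{\delta\to0}\Theta^\delta_R\le C\bigl(A_f+\JJ(K)\bigr)\,m(K/2)+\mu\int_{|v|\ge R}\jap v^kf .
$$
We integrate in time and let $\delta\to0$, using Fatou's lemma. Letting then $R\to\infty$, we obtain \eqref{eq:level}.
\end{proof}

\section{Uniqueness -- Proof of Theorem \ref{theo:uniq}}\label{sec:uniq}

The next proposition contains the small time estimate \eqref{eq:Kato}. We set
$$
\nu:=\frac{2sp}3=1-p\Bigl(1+\frac\gamma3\Bigr)\in(0,1).
$$
For $f_0\in\XX$ we fix a nonincreasing function $\eps_0$ such that
\begin{equation}\label{eq:eps0}
\int_{f_0>K}\jap v^kf_0^p\le\eps_0(K),\qquad\eps_0(K)\to0\ \text{ as }K\to\infty .
\end{equation}
In particular $m(0,K)\le K^{1-p}\eps_0(K)$.

\begin{prop}\label{prop:small}
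Let $f$ be a weak solution on $[0,T]$ with $f_0\in\XX$. There is $T_0>0$ such that $f(t)$ has a density for $t\le T_0$ and
\begin{equation}\label{eq:L3}
\sup_{\tau\le t\le T_0}\bigl(\|f(t)\|_{L^3}+J(f(t))\bigr)\le C_\tau\qquad\forall\,\tau\in(0,T_0).
\end{equation}
The constants $T_0$ and $C_\tau$ depend on $f$ only through $T$, $\eps_0$ and upper bounds for $\sup_tM_k(f)$ and $\|U_f\|_{L^1}$. Moreover, \eqref{eq:Kato} holds.
\end{prop}

\begin{proof}
The moment $M_k(f)$ is bounded by Lemma~\ref{lem:elem}. Let $K_j=2^j$ and $N=\max(6/(3+\gamma),3/\nu)$. We claim that for any small enough $\eta>0$ there are $j_0$ and $T_0$ such that
\begin{equation}\label{eq:ind}
m(t,K_j)\le\eta\,K_j^{1-p}\,(1+K_j^\nu t)^{-N}\qquad\forall\,t\in[0,T_0],\ \forall\,j\ge j_0 .
\end{equation}
The constants $C$ below do not depend on $\eta$, $j$, $j_0$ or $T_0$.

\step{Step 1. The first levels.} Inequality \eqref{eq:level} with $\mu=0$ gives
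\begin{equation}\label{eq:rough}
m(t,K)\le K^{1-p}\eps_0(K)+C\,K^{|\gamma|/3}\,t^{1/3}\qquad\forall\,K\ge1 .
\end{equation}
We fix $K_*\ge1$ with $\eps_0(K_*)\le1/16$, and then $T_*>0$ such that $m(t,K_*)\le1/8$ on $[0,T_*]$. This determines the constants $a_1$ and $c_1$ of Lemma~\ref{lem:level}.

Given $\eta\in(0,1)$, we choose $j_0\ge0$ and $j_1>j_0$ such that
$$
\eps_0(K_{j_0})\le2^{-N-2}\eta,\qquad K_{j_0}^{|\gamma|/3}\le K_{j_1}^\nu .
$$
By \eqref{eq:rough}, if $T_0\le\min(T_*,K_{j_1}^{-\nu})$ is small enough, then \eqref{eq:ind} holds for $j_0\le j\le j_1$.

\step{Step 2. Induction.} Let $j>j_1$, write $K=K_j$, and assume \eqref{eq:ind} for all indices $i$ with $j_0\le i<j$. The quantity $\JJ(t,K)$ only involves levels below $K/2$. Splitting its integral into dyadic pieces, we find
\begin{equation}\label{eq:Jsum}
\JJ(t,K)\le C\,K_{j_0}^{|\gamma|/3}+C\,\eta^{1+\gamma/3}\sum_{j_0\le i<j}K_i^\nu\,(1+K_i^\nu t)^{-N(1+\gamma/3)},
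\end{equation}
and in particular $\JJ(t,K)\le CK^\nu$.

Since $p<2$, condition \eqref{eq:hyp} holds with $a=2\eta K^{-p}$. If $2\eta\le a_1$, we may use \eqref{eq:level} with
$$
\mu=\Gamma K^\nu,\qquad\Gamma:=c_1(2\eta)^{-2s/3}.
$$
We take $\eta$ so small that $\Gamma\ge2N$. From $1+K^\nu t\le(1+K^\nu\tau)\,e^{K^\nu(t-\tau)}$ we get
$$
e^{-\mu(t-\tau)}(1+K^\nu\tau)^{-N}\le e^{-\mu(t-\tau)/2}(1+K^\nu t)^{-N}\qquad\text{for }0\le\tau\le t .
$$
The induction hypothesis gives $m(\tau,K/2)\le C\eta\,K^{1-p}(1+K^\nu\tau)^{-N}$. Inserting these bounds in \eqref{eq:level}, we obtain
$$
m(t,K)\le\eta\,K^{1-p}(1+K^\nu t)^{-N}\Bigl(\frac14+C\int_0^{T_0}A_f+\frac C\Gamma\Bigr).
$$
The last factor is at most $1$ if $\eta$, and then $T_0$, are small enough, independently of $j$. This proves \eqref{eq:ind}.

\step{Step 3. Conclusion.} For $t\in(0,T_0]$, \eqref{eq:ind} shows that $m(t,K)\to0$ as $K\to\infty$. Hence $f(t)$ has no singular part, and $|\{f(t)>\xi\}|\lesssim m(t,\xi/2)/\xi$ as in \eqref{eq:cheb}. Since $\nu N\ge3$, the layer cake formula gives
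$$
\|f(t)\|_{L^3}^3\le C\,K_{j_0}^2+C\sum_{j\ge j_0}K_j^{3-p}(K_j^\nu t)^{-N}\le C\,(K_{j_0}^2+t^{-N}).
$$
In the same way $J(f(t))\lesssim\JJ(t,\infty)$. We let $j\to\infty$ in \eqref{eq:Jsum}, recalling that $N(1+\gamma/3)\ge2$, and obtain
$$
J(f(t))\le C\,K_{j_0}^{|\gamma|/3}+C\,\eta^{1+\gamma/3}\,t^{-1}.
$$
One admissible value of $\eta$ gives \eqref{eq:L3}. As $\eta$ is arbitrarily small, we also get \eqref{eq:Kato}.
\end{proof}

We now recall the stability estimate of Fournier and Gu\'erin.

\begin{theo}[\cite{FG}]\label{theo:FG}
Assume \eqref{eq:kernel} with $-3<\gamma\le0$ and $0<s<1$. Let $f$ and $\tilde f$ be two curves of probability densities on $[\tau,t]$ with bounded energy. Assume that they satisfy the weak formulation for test functions with bounded second derivatives, and that $J(f)$ and $J(\tilde f)$ belong to $L^1(\tau,t)$. Then
$$
W_2(f(t),\tilde f(t))\le W_2(f(\tau),\tilde f(\tau))\,\exp\Bigl(C_B\int_\tau^t\bigl(J(f)+J(\tilde f)\bigr)\Bigr),
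$$
where $C_B$ only depends on $B$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{theo:uniq}]
We start with existence. If $p>1$, then $f_0$ has finite entropy and Theorem~\ref{theo:exist} applies. If $p=1$, then $\gamma=-2s>-2$, so that no bound on $U_f$ is needed. We then apply Lemma~\ref{lem:elem}(c) to $H$-solutions whose data are normalized truncations of $f_0$.

To prove (i), we apply Proposition~\ref{prop:small} to both solutions. We find $T_0>0$ such that they have densities on $[0,T_0]$ and
$$
C_B\bigl(J(f(t))+J(\tilde f(t))\bigr)\le\frac1{12\,t}\qquad\forall\,t\in(0,T_0].
$$
Since the two solutions have the same datum, Lemma~\ref{lem:elem}(b) gives $W_2(f(\tau),\tilde f(\tau))\le C\tau^{1/6}$. By Theorem~\ref{theo:FG}, for $0<\tau<t\le T_0$,
$$
W_2(f(t),\tilde f(t))\le C\,\tau^{1/6}\,(t/\tau)^{1/12}.
$$
Letting $\tau\to0$, we get $f(t)=\tilde f(t)$.

To prove (ii), let $t_*$ be the largest time such that $f=\tilde f$ on $[0,t_*]$. It exists by narrow continuity. If $t_*<T$, then $f(t_*)=\tilde f(t_*)\in\XX$, and (i) contradicts the maximality of $t_*$.

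Finally, if $\gamma+2s=0$, then $p=1$ and $k=2$. For a small $t_0>0$, the solutions agree on $[0,t_0]$, and $f(t_0)\in L^3$ has finite entropy. An $H$-solution issued from $f(t_0)$ stays in $\XX$. By (ii), both $f$ and $\tilde f$ coincide with it on $[t_0,T]$. This proves (iii).
\end{proof}

\section{Regularity -- Proof of Theorem \ref{theo:reg}}\label{sec:reg}

To use Theorem~\ref{theo:ISV}, we must turn the integral bounds \eqref{eq:L3} into pointwise decay. We do so for smooth solutions, by a barrier argument in the spirit of \cite{Sil,IMS}.

\begin{lem}\label{lem:point}
Let $q\ge0$, $\ell=2q+10/s$ and $T\le1$. Let $g\ge0$ be a smooth solution of \eqref{eq:B} on $[0,T]\times\R^3$ with mass $1$, which decays rapidly in $v$ together with its derivatives. Assume that
$$
J(g(t))+\|\jap v^\ell g(t)\|_{L^2}\le M\qquad\forall\,t\in[0,T].
$$
Then $g(t,v)\le C\,t^{-5/(2s)}\jap v^{-q}$, where $C$ only depends on $B$, $q$ and $M$.
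\end{lem}

\begin{proof}
Let $a=5/(2s)$, and let $(t,v)$ be a point where $t^a\jap v^qg$ reaches its maximum. Then $t>0$, and at this point $0\le a\,g/t+Q(g,g)$. By \eqref{eq:Carl} and \eqref{eq:cancel},
$$
Q(g,g)(v)=\mathrm{p.v.}\!\int\KK(h)\,\bigl(g(v+h)-g(v)\bigr)\,dh+c_b\,(\alpha*g)(v)\,g(v),
$$
where the kernel $\KK$ is even in $h$ and satisfies
$$
\KK(h)\approx|h|^{-3-2s}\int_{y\perp h,\ |y|\ge|h|}g(v+y)\,|y|^{\gamma+1+2s}\,dy .
$$
We split the integral at $|h|=\varrho$, for some $\varrho\le1$ to be chosen. To exchange the integrations in $h$ and $y$ we use \eqref{eq:swap}.

\step{Step 1. Short jumps.} By maximality, $g(v+h)\le g(v)\jap v^q\jap{v+h}^{-q}$. As $\KK$ is even, the region $|h|\le\varrho$ contributes at most
$$
C\,g(v)\int_{|h|\le1}|h|^2\,\KK(h)\,dh\le C\,g(v)\int g(v+y)\,|y|^{\gamma+2s}\,dy\le C\,g(v).
$$
In the last inequality we used $\gamma\le\gamma+2s\le0$ and the bound on $J(g)$. The term $c_b\,(\alpha*g)\,g$ is also at most $C\,g(v)$.

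\step{Step 2. Loss by long jumps.} The weighted $L^2$ bound provides $R$ and $\varrho_0\le1$ such that $g$ has mass at least $1/2$ in $B(0,R)\setminus B(v,2\varrho_0)$. Since $-2<\gamma+2s\le0$, for $\varrho\le\varrho_0$ we have
$$
\int_{|h|>\varrho}\KK(h)\,dh\gtrsim\varrho^{-2s}\int_{|y|\ge2\varrho}g(v+y)\,|y|^{\gamma+2s}\,dy\gtrsim\varrho^{-2s}\jap v^{-2}.
$$

\step{Step 3. Gain by long jumps.} If $y\perp h$, then $|v+h|^2+|v+y|^2=|v|^2+|v+h+y|^2$. Consequently $\jap v$ and $\jap y$ are both bounded by $C\jap{v+h}\jap{v+y}$. With $\bar g=\jap\cdot^\ell g$, this gives
$$
g(v+h)\,g(v+y)\lesssim\jap v^{-\ell/2}\jap y^{-\ell/2}\bigl(\bar g(v+h)^2+\bar g(v+y)^2\bigr).
$$
We bound $|h|^{-3-2s}$ by $\varrho^{-5}$. In the term containing $\bar g(v+h)^2$ we integrate first in $y$. In the other one we use \eqref{eq:swap} and integrate first in $h$. Since $\ell>10$, we find
$$
\int_{|h|>\varrho}\KK(h)\,g(v+h)\,dh\lesssim\varrho^{-5}\jap v^{-\ell/2}\,\|\bar g\|_{L^2}^2 .
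$$

\step{Step 4. Conclusion.} The previous estimates give
$$
\Bigl(c\,\varrho^{-2s}\jap v^{-2}-\frac Ct\Bigr)\,g(v)\le C\,\varrho^{-5}\jap v^{-\ell/2}.
$$
We choose $\varrho^{2s}=c'\,t\,\jap v^{-2}$, with $c'$ so small that $\varrho\le\varrho_0$ and that the bracket is at least $1$. Then $g(t,v)\le C\,t^{-a}\jap v^{5/s-\ell/2}=C\,t^{-a}\jap v^{-q}$ at the maximum point, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:reg}]
We may assume $n\ge8$. The solutions given by Theorem~\ref{theo:ISV} are then weak solutions which stay in $\XX$. By Theorem~\ref{theo:uniq}(ii), they coincide with any weak solution having the same datum. Let $q=q(n)$, and let $f$ be an $H$-solution with $M_\ell(f_0)<\infty$, where $\ell$ is chosen below. By Lemma~\ref{lem:elem}, $M_\ell(f(t))$ is locally bounded in time.

\step{Step 1. Almost every time is an admissible initial time.} Let $\vartheta=(p-1)/(p_s-1)\in[0,1)$. If $\ell\ge(k+|\gamma|p_s\vartheta)/(1-\vartheta)$, H\"older's inequality gives
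$$
\int\jap v^kf^p\le\|\jap v^\gamma f\|_{L^{p_s}}^{p_s\vartheta}\;M_\ell(f)^{1-\vartheta}.
$$
By \eqref{eq:dissip}, we have $f(t_0)\in\XX$ for a.e.\ $t_0>0$. We fix such a time.

\step{Step 2. Pointwise decay shortly after $t_0$.} For large $j$, let
$$
g_0^j=c_j\min(f(t_0),j)\,\indiq_{B(0,j)},
$$
where $c_j\in[1,2]$ normalizes the mass, and let $g^j$ be an $H$-solution with datum $g_0^j$. It coincides with the solution of Theorem~\ref{theo:ISV}. For positive times it is therefore smooth and rapidly decaying with all its derivatives.

The data $g_0^j$ have uniformly bounded entropy and moments of order $\ell$, and they satisfy \eqref{eq:eps0} with a common function $\eps_0$. By \eqref{eq:dissip} and Lemma~\ref{lem:elem}(a), the quantities $\|U_{g^j}\|_{L^1(0,1)}$ and $\sup_{[0,1]}M_\ell(g^j)$ are bounded uniformly in $j$. Hence \eqref{eq:L3} holds for $g^j$, with $T_0\le1$ and $C_\tau$ independent of $j$.

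We require $\ell\ge4\ell'$, where $\ell'=2q+10/s$. Since
$$
\|\jap v^{\ell'}g^j\|_{L^2}^2\le\|g^j\|_{L^3}^{3/2}\,M_{4\ell'}(g^j)^{1/2},
$$
Lemma~\ref{lem:point} applies on $[\tau,T_0]$. For every small $\tau>0$ it gives
$$
g^j(2\tau,v)\le C(\tau)\,\jap v^{-q}\qquad\text{uniformly in }j .
$$
By Lemma~\ref{lem:elem}(c), a subsequence of $(g^j)$ converges to a weak solution with datum $f(t_0)$. By Theorem~\ref{theo:uniq}(i), this limit equals $f(t_0+\cdot)$ for small times. We conclude that $\jap v^qf(t_1)\in L^\infty$ for times $t_1>t_0$ arbitrarily close to $t_0$.

\step{Step 3. Regularity and uniqueness.} On $[t_1,\infty)$, $f$ coincides with the solution of Theorem~\ref{theo:ISV} issued from $f(t_1)$. Since $t_0$ and $t_1$ can be taken arbitrarily small, $f$ is classical for $t>0$ and satisfies \eqref{eq:smooth}. If all the moments of $f_0$ are finite, this holds for every $n$, and the last assertion of Theorem~\ref{theo:ISV} shows that $f$ is $C^\infty$.

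In particular $f(t)\in\XX$ for every $t>0$. If also $f_0\in\XX$, Theorem~\ref{theo:uniq}(ii) shows that $f$ is the only weak solution.

\step{Step 4. The $H$-theorem.} Let $0<\tau<t$. The computation behind \eqref{eq:alg} is valid for any smooth convex function. We apply it to the classical solution $f$, with $\psi=1$ and the function $(x+\eps)\log(1+x/\eps)-x$, and we use \eqref{eq:cancel}. As $\eps\to0$, the associated functions $d(x,y)$ and $\Phi(x)$ increase to $x\log(x/y)-x+y$ and to $x$. The decay of $f$ allows us to pass to the limit, and we get
$$
H(f(\tau))-H(f(t))=\int_\tau^t\Bigl[\iiint B\,f_*\Bigl(f\log\frac f{f'}-f+f'\Bigr)-c_b\int(\alpha*f)\,f\Bigr].
$$
The bracket is the usual decomposition of $D(f)$, see \cite{ADVW}. Thus $H(f(t))+\int_\tau^tD=H(f(\tau))$. Since the energy is bounded, $H$ is lower semicontinuous along $f$, so that $\liminf_{\tau\to0}H(f(\tau))\ge H(f_0)$. This gives the inequality ``$\ge$'' in \eqref{eq:H}. The opposite one is part of Definition~\ref{def:H}.
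\end{proof}

\appendix

\section{Three identities for the collision operator}

\subsection{Carleman's formula}

For fixed $v$, we parametrize a collision by $v'=v+h$, $v'_*=v+y$ and $v_*=v+h+y$, with $y\perp h$. Then $|z|^2=|h|^2+|y|^2$, $\tan(\theta/2)=|h|/|y|$, and
\begin{equation}\label{eq:Carl}
\iint\Xi\,d\sigma\,dv_*=\int_{\R^3}\int_{y\perp h}\frac{4\,\Xi}{|h|\,|z|}\,dy\,dh
\end{equation}
for any function $\Xi\ge0$ of the collision, see \cite{Sil}. The two integrations are exchanged by
\begin{equation}\label{eq:swap}
\int_{\R^3}\int_{y\perp h}\Xi\,dy\,dh=\int_{\R^3}\int_{h\perp y}\frac{|h|}{|y|}\,\Xi\,dh\,dy .
\end{equation}

\subsection{The cancellation lemma}

For a radial function $\tilde\alpha$, \cite[Lemma 1]{ADVW} states that
\begin{equation}\label{eq:cancel}
\iint\tilde\alpha\,b\,(\Psi'-\Psi)\,d\sigma\,dv=(S*\Psi)(v_*),
\end{equation}
where
$$
S(z)=2\pi\int_0^{\pi/2}\Bigl[\frac1{\cos^3(\theta/2)}\,\tilde\alpha\Bigl(\frac{|z|}{\cos(\theta/2)}\Bigr)-\tilde\alpha(|z|)\Bigr]\,b\,\sin\theta\,d\theta .
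$$
For $\tilde\alpha=\alpha$ we have $S=c_b\,\alpha$, with $0<c_b<\infty$. For $\tilde\alpha=\alpha_r$, the bound $|\nabla\alpha_r|\lesssim|z|^{\gamma-1}$ shows that the bracket is $O(\theta^2|z|^\gamma)$. Hence $|S|\le C_0\,\alpha$, uniformly in $r$ and in any angular truncation of $b$.

\subsection{Commutation with Gaussians}

For $u\in C_c^2(\R^3)$ and $\GG=G_\delta\otimes G_\delta$, there holds
\begin{equation}\label{eq:Bob}
L(G_\delta*u)=\GG*(Lu)\qquad\text{in }\R^6 .
\end{equation}
This is a form of Bobylev's identity \cite{Bob}, and we recall its proof.

By \eqref{eq:Taylor} and dominated convergence, we may assume that $b$ is bounded. The loss part of $L$ is then multiplication by a constant. In the variables $v+v_*$ and $z$, the kernel $\GG$ is a product of two isotropic Gaussians. The gain part acts on $z$ alone, through the symmetric operator
$$
\mathcal M\Xi(z)=\int b(\hat z\cdot\sigma)\,\Xi(|z|\sigma)\,d\sigma,\qquad\hat z=z/|z| .
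$$
If $G$ is radial, the reflection which exchanges $\hat z$ and $\hat y$ gives
$$
\int b(\hat z\cdot\sigma)\,G(|z|\sigma-y)\,d\sigma=\int b(\hat y\cdot\sigma)\,G(z-|y|\sigma)\,d\sigma .
$$
Integrating against $\Xi(y)$ and using the symmetry of $\mathcal M$, we get $\mathcal M(G*\Xi)=G*(\mathcal M\Xi)$. We apply this to the function $(v,v_*)\mapsto u(v)$, whose convolution with $\GG$ is $(v,v_*)\mapsto G_\delta*u(v)$, and obtain \eqref{eq:Bob}.

\begin{thebibliography}{99}

\bibitem{ADVW} {\sc Alexandre, R., Desvillettes, L., Villani, C., and Wennberg, B.} Entropy dissipation and long-range interactions. {\em Arch. Ration. Mech. Anal. 152} (2000), 327--355.

\bibitem{AMUXY} {\sc Alexandre, R., Morimoto, Y., Ukai, S., Xu, C.-J., and Yang, T.} Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff. {\em Kyoto J. Math. 52} (2012), 433--463.

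\bibitem{AGL} {\sc Alonso, R., Gervais, P., and Lods, B.} Conditional integrability and stability for the homogeneous Boltzmann equation with very soft potentials. arXiv:2403.15613.

\bibitem{BA} {\sc Ben-Artzi, M.} Global solutions of two-dimensional Navier--Stokes and Euler equations. {\em Arch. Rational Mech. Anal. 128} (1994), 329--358.

\bibitem{Bob} {\sc Bobylev, A.~V.} The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules. {\em Soviet Sci. Rev. Sect. C Math. Phys. Rev. 7} (1988), 111--233.

\bibitem{BB} {\sc Bo{\l}botowski, K., and Bouchitt\'e, G.} Sharp inequalities between Zolotarev and Wasserstein distances in $\mathcal P_2(\R^d)$. Preprint, 2025.

\bibitem{CM} {\sc Carrapatoso, K., and Mischler, S.} Uniqueness and long time asymptotics for the parabolic-parabolic Keller--Segel equation. {\em Comm. Partial Differential Equations 42} (2017), 291--345.

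\bibitem{CS} {\sc Chaker, J., and Silvestre, L.} Entropy dissipation estimates for the Boltzmann equation without cut-off. {\em Kinet. Relat. Models 16} (2023); arXiv:2208.03546.

\bibitem{DM} {\sc Desvillettes, L., and Mouhot, C.} Stability and uniqueness for the spatially homogeneous Boltzmann equation with long-range interactions. {\em Arch. Ration. Mech. Anal. 193} (2009), 227--253.

\bibitem{DW} {\sc Desvillettes, L., and Wennberg, B.} Smoothness of the solution of the spatially homogeneous Boltzmann equation without cutoff. {\em Comm. Partial Differential Equations 29} (2004), 133--155.

\bibitem{DL} {\sc DiPerna, R.~J., and Lions, P.-L.} Ordinary differential equations, transport theory and Sobolev spaces. {\em Invent. Math. 98} (1989), 511--547.

\bibitem{DGJ} {\sc Dong, T., Guo, S., and Ji, J.} Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces. arXiv:2608.22579.

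\bibitem{EM} {\sc Ega\~na, G., and Mischler, S.} Uniqueness and long time asymptotic for the Keller--Segel equation: the parabolic-elliptic case. {\em Arch. Ration. Mech. Anal. 220} (2016), 1159--1194.

\bibitem{FG} {\sc Fournier, N., and Gu\'erin, H.} On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity. {\em J. Stat. Phys. 131} (2008), 749--781.

\bibitem{FHM} {\sc Fournier, N., Hauray, M., and Mischler, S.} Propagation of chaos for the 2D viscous vortex model. {\em J. Eur. Math. Soc. 16} (2014), 1423--1466.

\bibitem{FM} {\sc Fournier, N., and Mouhot, C.} On the well-posedness of the spatially homogeneous Boltzmann equation with a moderate angular singularity. {\em Comm. Math. Phys. 289} (2009), 803--824.

\bibitem{GIS} {\sc Golse, F., Imbert, C., and Silvestre, L.} Partial regularity in time for the space-homogeneous Boltzmann equation with very soft potentials. arXiv:2312.11079.

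\bibitem{GS} {\sc Guillen, N., and Silvestre, L.} The Landau equation does not blow up. {\em Acta Math. 234} (2025), 315--375.

\bibitem{HJ} {\sc He, L.-B., and Ji, J.} Regularity estimates for the non-cutoff soft potential Boltzmann equation with typical rough and slowly decaying data. arXiv:2305.05856.

\bibitem{HST1} {\sc Henderson, C., Snelson, S., and Tarfulea, A.} Classical solutions of the Boltzmann equation with irregular initial data. {\em Ann. Sci. \'Ec. Norm. Sup\'er. 58} (2025).

\bibitem{HST2} {\sc Henderson, C., Snelson, S., and Tarfulea, A.} Decay estimates and continuation for the non-cutoff Boltzmann equation. Preprint, 2023.

\bibitem{IMS} {\sc Imbert, C., Mouhot, C., and Silvestre, L.} Decay estimates for large velocities in the Boltzmann equation without cutoff. {\em J. \'Ec. polytech. Math. 7} (2020), 143--184.

\bibitem{ISV} {\sc Imbert, C., Silvestre, L., and Villani, C.} On the monotonicity of the Fisher information for the Boltzmann equation. {\em Invent. Math.} (2026); arXiv:2409.01183.

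\bibitem{LL} {\sc Lasry, J.-M., and Lions, P.-L.} A remark on regularization in Hilbert spaces. {\em Israel J. Math. 55} (1986), 257--266.

\bibitem{Rio} {\sc Rio, E.} Upper bounds for minimal distances in the central limit theorem. {\em Ann. Inst. Henri Poincar\'e Probab. Stat. 45} (2009), 802--817.

\bibitem{Sil} {\sc Silvestre, L.} A new regularization mechanism for the Boltzmann equation without cut-off. {\em Comm. Math. Phys. 348} (2016), 69--100.

\bibitem{Tabary} {\sc Tabary, C.} Weak-strong uniqueness for the Landau equation by a relative entropy method. arXiv:2505.21120.

\bibitem{V98} {\sc Villani, C.} On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations. {\em Arch. Rational Mech. Anal. 143} (1998), 273--307.

\bibitem{V25} {\sc Villani, C.} Fisher information in kinetic theory. arXiv:2501.00925.

\bibitem{Xu} {\sc Xu, L.} Uniqueness and propagation of chaos for the Boltzmann equation with moderately soft potentials. {\em Ann. Appl. Probab. 28} (2018), 1136--1189.

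\end{thebibliography}

\end{document}
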